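\documentclass[preprint]{elsarticle}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{conv}[lemma]{Convention}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\st}{{}^*}
\newcommand{\cont}{2^{\aleph_0}}
\newcommand{\calU}{\mathcal{U}}

\begin{document}

\begin{frontmatter}
\title{The asymptotic cones of Thompson's groups $F$ and $T$ are homeomorphic to Hilbert space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Combining nonstandard methods with infinite-dimensional topology, we show that every asymptotic cone of Thompson's group $F$ or $T$ is homeomorphic to the Hilbert space of density $\cont$. Hence these groups have just one asymptotic cone up to homeomorphism, whether or not the Continuum Hypothesis holds, and this cone is contractible. For $F$ this answers a question of Sapir.
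\end{abstract}
\end{frontmatter}

\section{Introduction}

An asymptotic cone of a finitely generated group is the space one sees after dividing the word metric by an infinite number. The notion goes back to Gromov~\cite{Gr} and to van den Dries and Wilkie~\cite{vDW}.

The construction involves an ultrafilter and a scaling factor, and one would like to know when these choices matter. They do not affect the homeomorphism type for nilpotent groups~\cite{Pan} or for hyperbolic groups~\cite{DP}. They do for some finitely generated groups (\cite{TV},~\cite{DS}), and even for some finitely presented ones~\cite{OS}. The answer can also depend on set theory: a uniform lattice in $SL_3(\R)$ has one asymptotic cone if the Continuum Hypothesis holds, and $2^{\cont}$ otherwise~\cite{KSTT}.

In~\cite[Problem 2.3]{Sa}, Sapir asked how many non-homeomorphic asymptotic cones Thompson's group $F$ has. We will answer this by identifying all the cones, and the same argument will cover Thompson's group $T$.

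\begin{thm}\label{main:thm}
Every asymptotic cone of $F$ or of $T$ is homeomorphic to the Hilbert space $\ell^2(\cont)$.
\end{thm}

Some topological properties of these cones were already known. Burillo showed that the cones of $F$ are infinite dimensional~\cite{Bu}. Golan and Sapir showed that the cones of $F$ and $T$ have no cut points~\cite{GS}. Both groups have quadratic Dehn function, by theorems of Guba~\cite{Gu} and Migliorini~\cite{Mi}, so their cones are simply connected by~\cite{Pap}. We improve the last fact as follows.

\begin{cor}
Each of $F$ and $T$ has exactly one asymptotic cone up to homeomorphism, and this cone is contractible.
\end{cor}

In particular, Riley's higher order isoperimetric and isodiametric inequalities for groups with $N$-connected cones~\cite{Ri} apply to $F$ and $T$ for every $N$.

Our starting point is the paper~\cite{Si}. There, Sisto uses the fact that an infinite internal set has at least $\cont$ elements to produce large separated subsets of asymptotic cones. He deduces that a separable cone is proper, so that the separable Hilbert space is not a cone. We will apply his idea to maps instead of points. An infinite internal set of small perturbations of the identity gives $\cont$ perturbations which stay apart at every point (Proposition~\ref{many:prop}). This is what is needed for one of the conditions in Toru\'nczyk's characterization of Hilbert spaces.

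We will also have to show that the cones are absolute retracts (Proposition~\ref{ar:prop}). The group is undistorted in the cube complex of Stein and Farley (\cite{St},~\cite{Fa}), where finitely many points can be averaged. The main step is to retract the cone of this complex onto the cone of the group (Proposition~\ref{retract:prop}). A sequence of such retractions will then give the remaining condition of Toru\'nczyk.

Sapir's problem also asks about Grigorchuk's groups and other self-similar groups, which we do not treat. Nor do we treat Thompson's group $V$, whose word metric is not comparable to the number of carets.

\section{Basic notation and definitions}

We write $B(x,r)$ for the open ball of center $x$ and radius $r$, and $\#A$ for the number of elements of a finite set $A$. The density of a metric space is the least cardinality of a dense subset.

A metric space $X$ is an \emph{absolute retract} if each continuous map to $X$ from a closed subset of a metric space $Z$ extends continuously to $Z$. An indexed family of subsets of $X$ is \emph{locally finite} (resp.\ \emph{discrete}) if each point has a neighborhood meeting the sets for only finitely many indices (resp.\ at most one index). Given an open cover $\calU$ of $X$, two maps $f,g$ with values in $X$ are \emph{$\calU$-close} if each pair $\{f(z),g(z)\}$ lies in a member of $\calU$.

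We will use the following theorem of Toru\'nczyk (\cite{To1},~\cite{To2}; for this formulation see also~\cite{BZ}).

\begin{thm}\label{tor:thm}
Let $X$ be a complete metric absolute retract of infinite density $\kappa$. Suppose that the following hold for each open cover $\calU$ of $X$.
\begin{enumerate}
\item There are continuous maps $f_k:X\to X$, $k\geq 1$, which are $\calU$-close to the identity and whose images form a locally finite family.
\item For each $n\in\N$ and each family of continuous maps $f_\alpha:[0,1]^n\to X$, $\alpha<\kappa$, there are continuous maps $g_\alpha$, $\calU$-close to $f_\alpha$, whose images form a discrete family.
\end{enumerate}
Then $X$ is homeomorphic to $\ell^2(\kappa)$.
\end{thm}

\section{Nonstandard extensions and asymptotic cones}

We follow the formalism of~\cite{Si}, where more details can be found.

\begin{conv}
We fix an arbitrary non-principal ultrafilter on $\N$, and $\st Z$ denotes the corresponding ultrapower of the set $Z$. We also fix an arbitrary positive infinite $\nu\in\st\R$.
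\end{conv}

Internal sets and functions are the ultraproducts of sequences of sets and functions. By the transfer principle, the constructions and estimates that we give for standard objects apply to internal ones, and we keep the same symbols for them. The real number infinitely close to a finite $\xi\in\st\R$ is denoted by $st(\xi)$, and $\xi\in O(\nu)$ means that $\xi/\nu$ is finite.

\begin{lemma}[{\cite[Lemma 5.1]{Si}}]\label{sisto:lem}
An internal set which is not finite has at least $\cont$ elements.
\end{lemma}

We only need this for $\{0,\dots,\mu\}$ with $\mu\in\st\N$ infinite. In that case it holds because $a\mapsto st(a/\mu)$ maps the set onto $[0,1]$.

\begin{defn}
Let $Z$ be a metric space and $p\in Z$. The asymptotic cone $C(Z,p,\nu)$ is the metric space associated to the pseudo-distance $st(d(x,y)/\nu)$ on $\{x\in\st Z: d(x,p)\in O(\nu)\}$. The point represented by $x$ is denoted by $[x]$.
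\end{defn}

Asymptotic cones are complete (see~\cite{vDW}), and bilipschitz equivalent spaces have bilipschitz equivalent cones. The cones of a countable space have at most $\cont$ points. The cones of a finitely generated group are those of a word metric. By homogeneity, the choice of basepoint does not matter for groups.

\section{Thompson's groups}

We refer to~\cite{CFP} for the definitions of $F$ and $T$ and for tree pair diagrams.

\begin{conv}
Either $G=F$ and $\Omega=[0,1]$, or $G=T$ and $\Omega=\R/\Z$. Points of $\R/\Z$ are represented by numbers in $[0,1)$.
\end{conv}

\begin{defn}
A \emph{chart} is a continuous injective map $c:(0,1)\to\Omega$ made of finitely many pieces of the form $x\mapsto 2^kx+q$, where $k\in\Z$, and where $q$ and the breakpoints are dyadic rationals. Its \emph{left end}, \emph{midpoint} and \emph{right end} are $c(0^+)$, $c(1/2)$ and $c(1^-)$. Its left and right \emph{children} are the charts $x\mapsto c(x/2)$ and $x\mapsto c((1+x)/2)$.
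\end{defn}

The elements of $G$ are the charts with dense image. The \emph{descendants} of $c$ are obtained by passing to a child zero or more times. The descendants of the identity $1\in G$ are called \emph{standard}. They are the affine parametrizations of the intervals $(i/2^n,(i+1)/2^n)$, and they form a rooted binary tree in which $n$ is the \emph{depth}. Any chart has only finitely many non-standard descendants.

Two charts $c,c'$ with disjoint images are \emph{consecutive} if the right end of $c$ is the left end of $c'$. In this case there is a unique chart with left child $c$ and right child $c'$, which we call their \emph{merge}.

\begin{defn}
A \emph{frame} is a finite set of charts whose images are disjoint and have dense union. To \emph{split} a chart of a frame is to replace it by its two children. Let $Y$ be the set of frames, with the graph structure in which two frames are adjacent if they differ by one splitting. For $v\in Y$, let $D(v)$ be the set of all descendants of charts of $v$.
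\end{defn}

This graph is the $1$-skeleton of the Stein--Farley complex. The group $G$ acts on it by composition on the left, and we identify $G$ with the set of frames consisting of one chart. The next lemma is a form of the known structure of this complex~\cite{Fa}.

\begin{lemma}\label{frames:lem}
A set $D$ of charts equals $D(v)$ for a (unique) frame $v$ if and only if
\begin{itemize}
\item[(a)] $D$ contains the children of its elements,
\item[(b)] if two elements of $D$ have intersecting images, then one of them is a descendant of the other,
\item[(c)] $D\triangle D(1)$ is finite.
\end{itemize}
Moreover, the graph distance on $Y$ is $d(v,w)=\#(D(v)\triangle D(w))$.
\end{lemma}

\begin{proof}
The set $D(v)$ clearly satisfies (a) and (b). Splitting a chart $c$ removes exactly $c$ from $D(v)$. Finitely many splittings turn $v$ into a frame of standard charts, which can also be reached from $1$ by splittings. This gives (c).

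Conversely, suppose that (a)--(c) hold. For $n$ large, $D$ contains all standard charts of depth $n$, and all but finitely many elements of $D$ descend from these. So the elements of $D$ which descend from no other element of $D$ form a finite set $v$, and the union of their images is dense. By (b) this is a frame, and by (a) we have $D=D(v)$.

Each edge changes $D(v)$ by one element, so $d(v,w)\geq\#(D(v)\triangle D(w))$. On the other hand, splitting the charts of $D(v)\setminus D(w)$, ancestors first, leads from $v$ to the frame corresponding to $D(v)\cap D(w)$. The same can be done from $w$.
\end{proof}

We write $|v|=d(1,v)$.

\subsection{Asymptotic cones of Thompson's groups}

For $g\in G$, the sets $D(g)\setminus D(1)$ and $D(1)\setminus D(g)$ correspond to the carets of the two trees in the reduced tree pair diagram of $g$. The number of these carets agrees with the word length of $g$ up to a multiplicative constant, by~\cite{BCS} for $F$ and by~\cite{BCST} for $T$. Hence the restriction of $d$ to $G$ is bilipschitz equivalent to a word metric, and we may use it to form the cone.

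\begin{conv}
From now on $X=C(G,1,\nu)$ and $M=C(Y,1,\nu)$, both with respect to $d$. Thus $X$ is a metric subspace of $M$. For $x\in M$ we write $|x|=d([1],x)$.
\end{conv}

\section{Averages and retractions}

The goal of this section is to prove that $X$ is an absolute retract. We will first extend maps with values in $M$, and then push them back into $X$.

\subsection{Averages of frames}

Fix a total order $\prec$ on the set of charts such that $c\prec c'$ whenever the image of $c$ is shorter than that of $c'$. Consider $\rho>0$, frames $v_1,\dots,v_n$, and weights $\lambda_i\geq0$ with sum $1$. Define the following functions on the set of charts:
$$f=\sum_i\lambda_i\mathbf{1}_{D(v_i)},\qquad u(c)=\frac1\rho\sum_{c'\preceq c}\min\{f(c'),1-f(c')\},\qquad \theta=\frac12+\frac{u}{4(1+u)}.$$
Only the charts in the finite set $\Sigma=\bigcup D(v_i)\setminus\bigcap D(v_i)$ contribute to $u$, and $1/2\leq\theta<3/4$.

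The set $D=\{c:f(c)>\theta(c)\}$ satisfies the conditions of Lemma~\ref{frames:lem}. Condition (a) holds because passing to a child cannot decrease $f$ or increase $\theta$. Condition (b) holds because two charts with $f>1/2$ lie in a common $D(v_i)$. Condition (c) holds because $\bigcap D(v_i)\subseteq D\subseteq\bigcup D(v_i)$.

\begin{defn}
The frame corresponding to $D$ is the \emph{average} $A_\rho(\lambda)$ of $v_1,\dots,v_n$ with weights $\lambda$.
\end{defn}

The average depends only on $\rho$ and $f$, so frames of weight $0$ can be added or discarded.

\begin{lemma}\label{average:lem}
\begin{enumerate}
\item For each frame $w$ we have $d(A_\rho(\lambda),w)\leq4\sum\lambda_id(v_i,w)$.
\item Suppose that $\#\Sigma\leq N\rho$ and that $\eta=(N+1)\sum|\lambda_i-\lambda'_i|$ is at most $1/8$. Then
$$d(A_\rho(\lambda),A_\rho(\lambda'))\leq 2^n\left(1+64(N+1)^2\eta\rho\right).$$
\end{enumerate}
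\end{lemma}

\begin{proof}
$(1)$ The function $|f-\mathbf{1}_{D(w)}|$ is at least $1/4$ on $D\triangle D(w)$, and its sum over all charts is $\sum\lambda_id(v_i,w)$.

$(2)$ Let $f',u',\theta',D'$ correspond to $\lambda'$, and set $\delta=\sum|\lambda_i-\lambda_i'|$. We have $|f-f'|\leq\delta$, hence $|\theta-\theta'|\leq|u-u'|\leq N\delta$. So each $c\in D\triangle D'$ satisfies $|f(c)-\theta(c)|\leq\eta$. In particular, $\min\{f(c),1-f(c)\}\geq1/8$.

It follows that the values of $u$ at distinct elements of $D\triangle D'$ differ by at least $1/(8\rho)$. As $0\leq u\leq N$, the values of $\theta$ at such elements differ by at least $1/(32(N+1)^2\rho)$. Therefore, for any number $q$, at most $1+64(N+1)^2\eta\rho$ elements of $D\triangle D'$ have $f(c)=q$, since all of them have $\theta(c)\in[q-\eta,q+\eta]$. Finally, $f$ takes at most $2^n$ values.
\end{proof}

\subsection{Retracting onto the cone of the group}

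To turn a frame into a group element we have to merge all its charts, and nearby frames should be merged in nearly the same way. We will proceed in rounds, each of which is governed by local data. A similar principle is used in computer science to build canonical balanced trees, see for example~\cite{MSU}.

\begin{defn}
The \emph{size} of a chart is the number of its non-standard descendants.

Let $c_1,\dots,c_m$ be consecutive charts of a frame. Their \emph{fusion} is the chart obtained by repeatedly merging the first two charts of the list, with one exception: if $m\geq3$ and the merge of $c_1,c_2$ is standard, then the very first step is to merge $c_2,c_3$ instead.
\end{defn}

The exception is there to ensure the following.

\begin{lemma}\label{fusion:lem}
For $3\leq i\leq m$, let $e_i$ be the descendant of the fusion which is formed from $c_1,\dots,c_i$. Then $e_i$ has size at least $i-2$.
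\end{lemma}

\begin{proof}
The merges of $c_1,c_2$ and of $c_2,c_3$ are not both standard, as $c_2$ cannot be both a right and a left child in the standard tree. So $e_3$ has a non-standard child. Descendants of standard charts are standard, hence $e_3,\dots,e_i$ are all non-standard.
\end{proof}

For a frame $v$, set $R(v)=D(1)\setminus D(v)$. This set has at most $|v|$ elements and is closed under taking ancestors in the standard tree.

\begin{defn}
Let $j\geq1$. A standard chart is \emph{$j$-heavy} for $v$ if its depth is divisible by $2^j$ and it has a descendant in $R(v)$ exactly $2^j-1$ levels below it. The ends of the $j$-heavy charts cut $[0,1)$ into intervals $[p,q)$, called the \emph{$j$-cells} of $v$.
\end{defn}

\begin{lemma}\label{cells:lem}
\begin{enumerate}
\item Each $(j+1)$-cell is a union of $j$-cells, and there are at most $1+2^{1-j}|v|$ $j$-cells.
\item Each $j$-cell contains the left ends of at most $L_j=2^{2^{j+1}}$ charts of $v$.
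\item If $w$ is obtained from $v$ by one splitting, then the $j$-heavy charts for $w$ are those for $v$ and at most one more.
\end{enumerate}
\end{lemma}

\begin{proof}
$(1)$ A $(j+1)$-heavy chart is $j$-heavy. Each $j$-heavy chart is the top of a descending path of $2^j$ elements of $R(v)$. These paths are pairwise disjoint, so there are at most $2^{-j}|v|$ $j$-heavy charts.

$(2)$ All interior points of the cell lie in the images of the same $j$-heavy charts. Let $\hat c$ be the deepest of these charts, or $\hat c=1$ if there are none.

Let $p$ be the left end of a chart of $v$, lying in the interior of the cell, and let $c$ be the standard chart with midpoint $p$. No chart of $v$ has $p$ in its image, so $c\in R(v)$. The standard charts whose images contain $p$ are $c$ and its ancestors, so $c$ descends from $\hat c$. Write the depth of $c$ as $a2^j+b$ with $0\leq b<2^j$. If $a\geq1$, the ancestor of $c$ of depth $(a-1)2^j$ is $j$-heavy. Hence, whatever $a$ is, $c$ lies fewer than $2^{j+1}$ levels below $\hat c$. This leaves at most $L_j-1$ possibilities for $p$. The left end of the cell accounts for at most one more chart.

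$(3)$ The set $R(w)$ is $R(v)$ with at most one chart added, and a standard chart has at most one standard ancestor $2^j-1$ levels above it.
\end{proof}

\begin{defn}
Let $k\geq1$ and $v\in Y$. Set $v_{k,k-1}=v$. For $j\geq k$, obtain $v_{k,j}$ from $v_{k,j-1}$ as follows. For each $j$-cell of $v$, list the charts of $v_{k,j-1}$ whose left ends lie in that cell, in increasing order of left ends. They are consecutive, and if there are any we replace them by their fusion.

For large $j$ there is a single $j$-cell, so $v_{k,j}$ is eventually equal to an element of $G$. We denote this element by $r_k(v)$.
\end{defn}

Notice that $r_k(v)$ is obtained from $v$ by $\#v-1$ merges. In particular $D(v)\subseteq D(r_k(v))$, and $r_k$ is the identity on $G$.

\begin{lemma}\label{lip:lem}
Set $K_j=(4j+4)L_j+1$. For all $j\geq k$ and all frames $v,w$,
$$d(r_k(v),r_k(w))\leq K_j\,d(v,w)+2^{1-j}(|v|+|w|).$$
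\end{lemma}

\begin{proof}
The frame $v_{k,j}$ has at most one chart for each $j$-cell, so $d(v_{k,j},r_k(v))\leq2^{1-j}|v|$ by Lemma~\ref{cells:lem}-(1). The same holds for $w$. It is therefore enough to prove that $v\mapsto v_{k,j}$ is $K_j$-Lipschitz, and for this we can assume that $w$ is obtained from $v$ by splitting one chart $c$.

Call a $j$-cell of $v$ \emph{bad} if it contains the left end of $c$, the midpoint of $c$, or an end of a chart which is $i$-heavy for $w$ but not for $v$, for some $i\leq j$. By Lemma~\ref{cells:lem}-(3) there are at most $2j+2$ bad cells.

Any other $j$-cell of $v$ is also a $j$-cell of $w$. For each $i\leq j$ it is divided into $i$-cells in the same way for $v$ and $w$, and the same charts of $v$ and $w$ have their left ends in it. These data determine the contribution of the cell to $v_{k,j}$ and to $w_{k,j}$, so the two contributions agree.

We can thus go from $v_{k,j}$ to $w_{k,j}$ by undoing the merges in the bad cells, splitting $c$, and performing the merges prescribed by $w$ inside the bad cells. By Lemma~\ref{cells:lem}-(2), the first and the last stage take at most $(2j+2)L_j$ steps each.
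\end{proof}

\begin{prop}\label{retract:prop}
For each finite $k\geq1$, the formula $r_k([v])=[r_k(v)]$ defines a continuous retraction $r_k:M\to X$.
\end{prop}

\begin{proof}
We apply Lemma~\ref{lip:lem} to elements of $\st Y$, with $j$ finite. Taking $w=1$ shows that $|r_k(v)|\in O(\nu)$ whenever $|v|\in O(\nu)$. For $x=[v]$ and $y=[w]$ in $M$ we get
$$d([r_k(v)],[r_k(w)])\leq K_j\,d(x,y)+2^{1-j}(|x|+|y|).$$
Since $j$ can be taken arbitrarily large, the map is well defined and uniformly continuous on bounded sets. It is the identity on $X$.
\end{proof}

We can now run Dugundji's extension argument~\cite{Du}, with averages in place of convex combinations.

\begin{prop}\label{ar:prop}
$X$ is an absolute retract.
\end{prop}

\begin{proof}
Let $Z_0$ be a non-empty closed subset of a metric space $Z$ and let $\psi:Z_0\to X$ be continuous. By Proposition~\ref{retract:prop}, it suffices to extend $\psi$ to a continuous map $Z\to M$.

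Choose a locally finite partition of unity $\{\lambda_i\}$ on $Z\setminus Z_0$ such that each $\lambda_i$ is supported in a ball $B(z_i,d(z_i,Z_0)/2)$. Choose $p_i\in Z_0$ with $d(z_i,p_i)\leq2d(z_i,Z_0)$, and $g_i\in\st G$ with $[g_i]=\psi(p_i)$. For $z\notin Z_0$, let $v(z)\in\st Y$ be the average, with parameter $\rho=\nu$, of the finitely many $g_i$ with $\lambda_i(z)>0$, taken with weights $\lambda_i(z)$. By Lemma~\ref{average:lem}-(1) we have $|v(z)|\in O(\nu)$, and we set $\psi(z)=[v(z)]$.

Near a point of $Z\setminus Z_0$ only a fixed finite list of the $g_i$ is involved, and for this list $\#\Sigma\leq N\nu$ with $N$ finite. Dividing the estimate of Lemma~\ref{average:lem}-(2) by $\nu$ shows that $\psi$ is continuous there.

Now let $p\in Z_0$ and $z\notin Z_0$. If $\lambda_i(z)>0$, then $d(z_i,Z_0)\leq2d(z,p)$, and so $d(p_i,p)\leq6d(z,p)$. Lemma~\ref{average:lem}-(1) gives
$$d(\psi(z),\psi(p))\leq4\sup\{d(\psi(q),\psi(p)):q\in Z_0,\ d(q,p)\leq6d(z,p)\}.$$
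Hence $\psi$ is continuous at $p$ as well.
\end{proof}

\section{Use of nonstandard methods for Thompson's groups}

In this section we construct the perturbations required by Theorem~\ref{tor:thm}. We will split a group element into many charts, modify some of them, and merge everything again.

Say that a chart is \emph{spinal} if its image contains $(0,\epsilon)$ for some $\epsilon>0$. Each $g\in G$ is spinal, and each spinal chart has exactly one spinal child. So the spinal charts in $D(g)$ form a sequence
$$g=\sigma_{\chi(g)},\ \sigma_{\chi(g)+1},\ \sigma_{\chi(g)+2},\ \dots,$$
in which each term is a child of the previous one. We choose the first index $\chi(g)\in\Z$ so that $\sigma_i$ is standard of depth $i$ for large $i$. Let $s_i$ be the non-spinal child of $\sigma_i$.

Fix $\tau\in F$ whose reduced diagram has two carets in each tree, so that $|\tau|=4$. For any chart $c$, the chart $c\circ\tau$ is different from $c$ and has the same image. The sets of descendants of these two charts have symmetric difference of cardinality $4$.

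\begin{defn}
For $g\in G$, $n\in\N$ and $b:\Z\to\{0,1\}$, let $E_b(g,n)$ be the frame
$$\{\sigma_{\chi(g)+n}\}\cup\{s_i\circ\tau^{b(i)}:\chi(g)\leq i<\chi(g)+n\}.$$
\end{defn}

\begin{lemma}\label{expand:lem}
\begin{enumerate}
\item $d(g,E_b(g,n))\leq5n$ and $d(g,r_k(E_b(g,n)))\leq6n$.
\item $d(E_b(g,n),E_b(h,n'))\leq11\,d(g,h)+5|n-n'|$.
\item The distance between $r_k(E_b(g,n))$ and $r_k(E_{b'}(g,n))$ is at least the number of $i\in[\chi(g),\chi(g)+n)$ with $b(i)\neq b'(i)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Splitting $\sigma_i$ and then replacing $s_i$ by $s_i\circ\tau^{b(i)}$ changes the characteristic function of the set of descendants by a function $\Delta(\sigma_i,b(i))$. This function depends only on $\sigma_i$ and $b(i)$, and its $\ell^1$-norm is at most $5$. We have
$$\mathbf{1}_{D(E_b(g,n))}=\mathbf{1}_{D(g)}+\sum_{\chi(g)\leq i<\chi(g)+n}\Delta(\sigma_i,b(i)).$$

$(1)$ The first inequality is immediate from this formula. The second follows because $E_b(g,n)$ has $n+1$ charts.

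$(2)$ The spinal charts in $D(g)\cap D(h)$ form a common tail of the sequences of $g$ and $h$, and they have the same indices in both. Let $p$ be the first index of this tail. Then $(p-\chi(g))+(p-\chi(h))\leq d(g,h)$, and in particular $|\chi(g)-\chi(h)|\leq d(g,h)$.

Compare the sums above for $(g,n)$ and $(h,n')$. Together they have at most $d(g,h)$ terms with $i<p$. The terms with $i\geq p$ cancel, except for at most $|\chi(g)+n-\chi(h)-n'|\leq d(g,h)+|n-n'|$ of them. This gives the estimate.

$(3)$ For each such $i$, one of the two group elements has $s_i$ as a descendant and the other has $s_i\circ\tau$. Neither has both, by Lemma~\ref{frames:lem}-(b). So $s_i$ lies in the symmetric difference of their sets of descendants.
\end{proof}

For finite $k\geq1$ and internal $b:\st\Z\to\{0,1\}$, define $\phi_{k,b}:X\times[0,1]\to X$ by
$$\phi_{k,b}([g],t)=r_k\big([E_b(g,\lfloor t\nu/6\rfloor)]\big).$$
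By Lemma~\ref{expand:lem} and Proposition~\ref{retract:prop}, this map is well defined and continuous, and
\begin{equation}\label{small:eq}
d(\phi_{k,b}(x,t),x)\leq t.
\end{equation}
We will first vary $b$, and then $k$.

\begin{prop}\label{many:prop}
There is a set $\mathcal B$ of $\cont$ internal functions $\st\Z\to\{0,1\}$ such that
$$d(\phi_{1,b}(x,t),\phi_{1,b'}(x,t))\geq t/12$$
for all distinct $b,b'\in\mathcal B$, all $x\in X$ and all $t\in[0,1]$. In particular, $X$ has density $\cont$.
\end{prop}

\begin{proof}
For $a\in\st\N$, let $b_a(i)$ be the residue of $\lfloor i/2^a\rfloor$ modulo $2$. The set $\mathcal B=\{b_a:2^a\leq\sqrt\nu\}$ is internal and contains $b_a$ for each finite $a$. By Lemma~\ref{sisto:lem} it has at least $\cont$ elements, and it has no more than $\st\N$ does.

If $a<a'$, then $b_a$ and $b_{a'}$ differ on exactly half of any $2^{a'+1}$ consecutive integers. So two distinct elements of $\mathcal B$ differ on at least $n/2-\sqrt\nu$ of any $n$ consecutive integers. The inequality now follows from Lemma~\ref{expand:lem}-(3) with $n=\lfloor t\nu/6\rfloor$.

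Taking $t=1$ gives $\cont$ points at pairwise distance at least $1/12$, while $X$ has at most $\cont$ points.
\end{proof}

The maps $r_k$ for different $k$ can be told apart by the sizes of the charts they create. For finite $k\geq1$, set
$$m_k([g])=st\left(\frac{\#\{c\in D(g):\ k\leq\text{size}(c)\leq kL_k\}}{\nu}\right).$$
Here we are counting the elements of $D(g)$ in a fixed set of non-standard charts. So $m_k$ is a well defined $1$-Lipschitz function on $X$, by Lemma~\ref{frames:lem}.

\begin{prop}\label{escape:prop}
Let $x\in X$ and $t\in[0,1]$, and set $\epsilon_k=(k+1)2^{1-k}+1/k$.
\begin{enumerate}
\item $m_k(x)\to0$ as $k\to\infty$.
\item $m_k(\phi_{k,0}(x,t))\geq t/6-\epsilon_k(|x|+1)$, where the subscript $0$ is the zero function.
\end{enumerate}
\end{prop}

\begin{proof}
Let $x=[g]$.

$(1)$ For finite $i\geq1$, set $p_i=st(\#\{c\in D(g):\text{size}(c)=i\}/\nu)$. At most $|g|$ elements of $D(g)$ are non-standard, so $\sum_{i\geq1}p_i\leq|x|$. The number $m_k(x)$ is bounded by the tail $\sum_{i\geq k}p_i$ of this convergent series.

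$(2)$ Let $n=\lfloor t\nu/6\rfloor$, $v=E_0(g,n)$ and $h=r_k(v)$. By Lemma~\ref{expand:lem}-(1), both $|v|$ and $|h|$ are at most $|g|+\nu$. The first round in the construction of $h$ divides the $n+1$ charts of $v$ into lists and fuses each list. By Lemma~\ref{cells:lem}, there are at most $1+2^{1-k}|v|$ lists, each of length at most $L_k$.

For each list, consider the charts $e_i$ of Lemma~\ref{fusion:lem} with $i\geq k+2$. They are distinct elements of $D(h)$ of size at least $k$. Over all lists, their number is at least
$$n-(k+1)(1+2^{1-k}|v|).$$
If one of them has size greater than $kL_k$, then so does the fusion of its list. The sizes of all the fusions add up to at most $|h|$, so this happens for at most $|h|/(kL_k)$ lists. These lists account for at most $|h|/k$ of the charts $e_i$. We discard those charts, divide by $\nu$ and take standard parts.
\end{proof}

We are ready to prove Theorem~\ref{main:thm}, which in our notation reads as follows.

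\begin{thm}
$X$ is homeomorphic to $\ell^2(\cont)$.
\end{thm}

\begin{proof}
The space $X$ is complete, and it is an absolute retract of density $\cont$ by Propositions~\ref{ar:prop} and~\ref{many:prop}. Fix an open cover $\calU$ of $X$. We have to check the two conditions of Theorem~\ref{tor:thm}. Set
$$t(x)=\tfrac12\sup\{r\in(0,1]:B(x,r)\text{ lies in a member of }\calU\}.$$
This function is $1/2$-Lipschitz and takes values in $(0,1/2]$. By~\eqref{small:eq}, each of the continuous maps $\Phi_{k,b}(x)=\phi_{k,b}(x,t(x))$ is $\calU$-close to the identity. We also have
\begin{equation}\label{near:eq}
d(\Phi_{k,b}(x),y)\leq t(y)/2\quad\Longrightarrow\quad t(x)\geq t(y)/2\ \text{ and }\ |x|\leq|y|+1.
\end{equation}
Indeed, the hypothesis gives $d(x,y)\leq t(x)+t(y)/2\leq 1$, and so $t(y)\leq\frac32t(x)+\frac14t(y)$.

$(1)$ Let $f_k=\Phi_{k,0}$, and fix $y\in X$. Suppose that $f_k(x)\in B(y,t(y)/24)$ for some $x$. Using~\eqref{near:eq}, Proposition~\ref{escape:prop}-(2) and the fact that $m_k$ is $1$-Lipschitz, we get
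$$m_k(y)\geq\frac{t(y)}{12}-\epsilon_k(|y|+2)-\frac{t(y)}{24}.$$
As $k\to\infty$, the right-hand side tends to $t(y)/24>0$, while the left-hand side tends to $0$ by Proposition~\ref{escape:prop}-(1). So the ball meets $f_k(X)$ for only finitely many $k$.

$(2)$ Consider continuous maps $f_\alpha:[0,1]^n\to X$, for $\alpha<\cont$. We will set $g_\alpha=\Phi_{1,b_\alpha}\circ f_\alpha$, choosing $b_\alpha\in\mathcal B$ by transfinite recursion so that
\begin{equation}\label{far:eq}
d(g_\alpha(z),y)\geq\frac{t(f_\alpha(z))}{24}\quad\text{for all }z\in[0,1]^n\text{ and }y\in P_\alpha=\bigcup_{\beta<\alpha}g_\beta([0,1]^n).
\end{equation}
At stage $\alpha$, the set $P_\alpha$ is a union of fewer than $\cont$ compact sets. So $[0,1]^n\times P_\alpha$ has a dense subset of cardinality less than $\cont$. By Proposition~\ref{many:prop}, for each pair $(z,y)$ in this subset the inequality fails for at most one choice of $b_\alpha$. Since $\mathcal B$ has $\cont$ elements, some choice works for all these pairs. By continuity it satisfies~\eqref{far:eq}.

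Finally, fix $y\in X$ and suppose that $B(y,t(y)/100)$ contains $g_\alpha(z)$ and $g_\beta(z')$, with $\beta<\alpha$. By~\eqref{near:eq} we have $t(f_\alpha(z))\geq t(y)/2$, so by~\eqref{far:eq} these two points are at distance at least $t(y)/48$. This is impossible, as the ball has diameter at most $t(y)/50$. Hence the images of the maps $g_\alpha$ form a discrete family.
\end{proof}

\end{document}
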